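# The Mertens function and negative moments of ζ under the Riemann Hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Riemann Hypothesis (RH), we prove that
$$M(x)=\sum_{n\le x}\mu(n)\ll\sqrt x\,\exp\big(C\sqrt{\log x}\,(\log\log x)^{-3/2}\big).$$
In mean square, we replace the exponent 1/2 of $\log x$ by a number smaller than 2/5. We also prove Gonek's conjecture for the first negative moment of $\zeta(\frac12+\alpha+it)$ throughout the range $1/\log T\le\alpha\le1$. The main new tools are unconditional estimates for Dirichlet polynomials over primes beyond the range of the mean value theorem.

## 1. Introduction

### Previous results

Littlewood showed that RH is equivalent to $M(x)\ll x^{1/2+\varepsilon}$. Under RH, the bound $M(x)\ll\sqrt x\,e^{O(E(x))}$ is known with the following functions $E$.

| Authors | $E(x)$ |
|---|---|
| Titchmarsh [20], made explicit by Simonič [18] | $\log x/\log\log x$ |
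| Maier–Montgomery [15] | $(\log x)^{39/61}$ |
| Soundararajan [19] | $\sqrt{\log x}\,(\log\log x)^{14}$ |
| Balazard–de Roton [2] | $\sqrt{\log x}\,(\log\log x)^{5/2+\varepsilon}$ |
| Bui–Florea–Heycock [7] | $\sqrt{\log x}\,(\log\log x)^{-1/2}$ |

The problem is governed by the negative moments
$$I_q(\alpha,T)=\frac1T\int_T^{2T}|\zeta(\tfrac12+\alpha+it)|^{-q}\,dt .$$
Gonek [11] conjectured that $I_q(\alpha,T)\asymp\alpha^{-q^2/4}$ for $1/\log T\le\alpha\le1$, and he proved the lower bound under RH.

Building on Bui and Florea [6], the paper [7] proves the upper bound down to $\alpha\asymp1/\log T$ when $q<1$. For $q>1$ it requires $\alpha\ge C(\log T)^{-1/q}/\log\log T$. The case relevant to $M(x)$ is $q=1$, and it remained open. At $\alpha=1/\log T$, the bound for $I_1$ in [7, Theorem 1.2] exceeds every power of $\log T$.

A proof of RH was announced in November 2026 [1]. We do not use it, and we keep RH as a hypothesis.

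### New results

**Theorem 1.** Assume RH. There is a constant $C$ such that, for large $x$,
$$M(x)\ll\sqrt x\,\exp\Big(\frac{C\sqrt{\log x}}{(\log\log x)^{3/2}}\Big).$$

**Theorem 2.** Assume RH. For every real $p\ge2$ there is $\theta_p<p/(2p+1)$ such that
$$\int_1^x\Big|\frac{M(u)}{\sqrt u}\Big|^p\frac{du}u\ll_p\exp\big((\log x)^{\theta_p}\big).$$
In particular, with $\theta=\theta_2<2/5$, we have $|M(u)|\le\sqrt u\exp((\log x)^{\theta})$ for all $u\in[1,x]$ outside a set of measure $O(x\exp(-(\log x)^\theta))$.

For $p=2$ this is the integral in the weak Mertens conjecture. I know of no stated bound for it, under RH alone, with an exponent below 1/2. The exponent $2/5+\varepsilon$ can be extracted from [6, Theorem 1.2] by Plancherel's theorem, and Theorem 2 goes beyond that too.

**Theorem 3.** Assume RH, and let $T$ be large.

(i) Uniformly for $1/\log T\le\alpha\le1$,
$$\frac1T\int_T^{2T}\frac{dt}{|\zeta(\frac12+\alpha+it)|}\asymp\alpha^{-1/4}.$$

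(ii) For each fixed $q>1$ there is $C_1$ such that $I_q(\alpha,T)\asymp\alpha^{-q^2/4}$ whenever $C_1(\log T)^{-1/q}(\log\log T)^{-2+1/q}\le\alpha\le1$.

All three theorems follow from one estimate. Put
$$L=\log T,\qquad V^*=\Big\lceil\frac{L}{2\log L}\Big\rceil,\qquad \mathcal M=\min(L,1/\alpha)^{q^2/4}.$$

**Theorem 4.** Assume RH. There is an absolute constant $c>0$ with the following property. For each $q>0$ there are $C$ and $T_0$ such that, for all $T\ge T_0$ and $0<\alpha\le1$,
$$I_q(\alpha,T)\ll_q\mathcal M\sum_{3\le V\le V^*}\bigg(\frac{C}{V\log V}\Big(1+\frac V{\alpha L}\Big)^{q+C/\log V}\exp\Big(-\frac{cV\log^2V}{L}\Big)\bigg)^V. \tag{1}$$

### Method and limitations

As in [19], we bound $1/|\zeta|$ by means of a Dirichlet polynomial over the primes up to $T^{1/V}$. Informally, $V$ counts the zeros clustered near $t$. The $2V$-th moment shows that the polynomial is large with probability about $V^{-V}$. We improve this in two ways.

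1. The coefficients vanish linearly at $T^{1/V}$, and slightly smaller primes admit higher moments. Together these facts gain a factor $(\log V)^{-V}$, which gives Theorem 3(i).
2. A high power of the polynomial is supported on a sparse set of integers. This lets us use powers longer than $T$ and gain a factor $\exp(-c(V\log V)^2/L)$. The tool is the large sieve, except for primes near $L^2$, where we need Bourgain's sum-product theorem.

We do not lower the exponent 1/2 of $\log x$ in the pointwise bound, and we do not compute $c$ or $\theta_p$. The final remark shows that $\theta_2<1/3$ would improve the Goldston–Gonek bound for multiplicities of zeros.

## 2. Notation and quoted results

Throughout, $T$ is large, and $\mathbb E$ and $\mathbb P$ refer to $t$ chosen uniformly from $[T,2T]$. In Sections 3–5 the letter $p$ denotes a prime. We write $e(x)=e^{2\pi ix}$. The constant $C$ may change from line to line, and in Sections 5 and 6 constants may depend on $q$.

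We use the mean value theorem and the large sieve [14, Theorems 9.1 and 7.13]:
$$\mathbb E\Big|\sum_{n\le T}a_nn^{-it}\Big|^2\ll\sum|a_n|^2,\qquad \sum_{f\le Q}\ \sum_{\substack{\chi\bmod f\\ \text{primitive}}}\Big|\sum_{n\le N}a_n\chi(n)\Big|^2\le(Q^2+N)\sum|a_n|^2.$$
For a Dirichlet polynomial of any length,
$$\mathbb E\Big|\sum a_nn^{-it}\Big|^2\ll\sum_{|\log(m/n)|\le1/T}|a_ma_n|. \tag{2}$$
To see this, insert the weight $\big(\sin(t/2T)/(t/2T)\big)^2$, integrate over $\mathbb R$, and expand the square.

We also use the following consequence of the discretized sum-product theorem. It is [3, Theorem 7], in the form given in [4, Proposition 3.2].

**Theorem B (Bourgain).** There are absolute constants $r\in\mathbb N$ and $\epsilon_0\in(0,1)$ with the following property. Let $\xi\ge1$, and let $\nu_1,\dots,\nu_r$ be Borel measures on $[1/2,1]$ of mass at most 1. Suppose that
$$\nu_i([x-\varrho,x+\varrho])\le\varrho^{1/4}\qquad\text{for all } i,\text{ all } x,\text{ and }\xi^{-1}\le\varrho\le\xi^{-\epsilon_0}.$$
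Then
$$\int e(\xi x_1\cdots x_r)\,d\nu_1(x_1)\cdots d\nu_r(x_r)\ll\xi^{-\epsilon_0}.$$

## 3. A lower bound for |ζ|

The next inequality is essentially that of Carneiro and Chandee [8]; see also [6, Lemma 2.1]. We give a direct proof, uniform in $\alpha$.

**Lemma 5.** Assume RH. Let $T\le t\le2T$, $2\le X\le T$ and $0<\alpha\le1$. Put $\lambda=\log\big(1+\frac1{\alpha\log X}\big)$. Then
$$\log\frac1{|\zeta(\frac12+\alpha+it)|}\le\frac{L\lambda}{\log X}-\Re\sum_{2\le n\le X}\frac{\Lambda(n)w(n)}{n^{1/2+it}\log n}+O(1),$$
where the weights $w(n)$ do not depend on $t$ and satisfy
$$w(n)=n^{-\alpha}+O\Big(\lambda\frac{\log n}{\log X}\Big),\qquad 0\le w(n)\ll(1+\lambda)\frac{\log(X/n)}{\log X}. \tag{3}$$

*Proof.* Let $s_0=\frac12+it$ and $0<\beta\le2$. Define
$$\Sigma=\sum_{n\le X}\frac{\Lambda(n)}{n^{s_0}}\big((X/n)^\beta-(X/n)^{-\beta}\big)=\frac1{2\pi i}\int_{(3)}-\frac{\zeta'}{\zeta}(s_0+z)\frac{2\beta X^z}{z^2-\beta^2}\,dz .$$
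Moving the contour to the left gives
$$\Sigma=-X^\beta\frac{\zeta'}\zeta(s_0+\beta)+X^{-\beta}\frac{\zeta'}\zeta(s_0-\beta)+\sum_\gamma\frac{2\beta X^{i(\gamma-t)}}{\beta^2+(\gamma-t)^2}+O(\beta/T).$$
The error term accounts for the pole and the trivial zeros.

Put $F=\sum_\gamma\beta/(\beta^2+(\gamma-t)^2)$ and $D=\Re\frac{\zeta'}\zeta(s_0+\beta)$. The Hadamard product and Stirling's formula give
$$F=D+G,\qquad\Re\frac{\zeta'}\zeta(s_0-\beta)=-F-G+O(\beta/T),$$
where $2G=\log(t/2\pi)+O(1/T)\le L-1$. The sum over $\gamma$ in the formula for $\Sigma$ has modulus at most $2F$. Taking real parts, we obtain
$$(X^\beta+X^{-\beta}-2)D\le2G(1-X^{-\beta})-\Re\Sigma+O(\beta/T)\le L(1-X^{-\beta})-\Re\Sigma .$$
The last step uses $1-X^{-\beta}\gg\beta$. Hence
$$D\le\frac L{X^\beta-1}-\Re\sum_{n\le X}\frac{\Lambda(n)}{n^{s_0+\beta}}\cdot\frac{1-(n/X)^{2\beta}}{(1-X^{-\beta})^2}.$$

Integrate over $\alpha\le\beta\le2$. In the last sum, the integration may be extended to infinity at a cost of $O(1)$. Put $a=\alpha\log X$ and $\theta=\log n/\log X$. Since $\int_a^\infty dy/(e^y-1)\le\lambda$, we get the stated inequality with
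$$w(n)=\theta\int_a^\infty e^{-\theta y}\frac{1-e^{-2(1-\theta)y}}{(1-e^{-y})^2}\,dy .$$

The integrand is $e^{-\theta y}+O(1/(e^y-1))$, uniformly for $0\le\theta\le1$. This gives the first estimate in (3), and also the second when $\theta\le1/2$. When $\theta>1/2$, the integrand is at most $2(1-\theta)ye^{-y/2}(1-e^{-y})^{-2}$, which gives the second estimate. ∎

## 4. Prime polynomials beyond the mean value theorem

The two lemmas in this section are unconditional. The first treats products of many small primes by the large sieve, as in work on smooth numbers in progressions [9, 12].

**Lemma 6.** Fix $0<\kappa\le1/2$ and put $\epsilon=\kappa/40$. Suppose that $Y\ge L^{2+\kappa}$, that $k\ge L^{2/3}$ is an integer, and that
$$Y^k\le TL^{\epsilon k}.$$
Let $|b_p|\le1$ and $\sigma^2=\sum_{p\le Y}|b_p|^2/p$. Then
$$\mathbb E\Big|\sum_{p\le Y}\frac{b_p}{p^{1/2+it}}\Big|^{2k}\ll k!\,(\sigma^2+L^{-\epsilon})^k .$$

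*Proof.* Put $H=L^{\epsilon k}$. The hypotheses imply $T\ge Y^{0.9k}$ and $k\le L$.

Let $r_j(m)\le j!$ be the number of ordered $j$-tuples of primes $\le Y$ with product $m$. If $g$ has $k-j$ prime factors, counted with multiplicity, then $r_k(gm)\le\binom kjr_{k-j}(g)r_j(m)$. Apply (2) and extract the greatest common divisor. The moment is
$$\ll\sum_{j=0}^k\binom kj^2(k-j)!\,\sigma^{2(k-j)}E_j,\qquad\text{where}\quad E_j=\sum_{\substack{(m,n)=1\\|\log(m/n)|\le1/T}}\frac{r_j(m)r_j(n)}{\sqrt{mn}} .$$
By the binomial theorem, it suffices to prove $E_j\le j!L^{-\epsilon j}$. We have $E_0=1$.

Let $j\ge1$ and suppose $E_j\ne0$. Every contributing pair satisfies $m,n\ge T/2$ and $0<|m-n|\le2H$. In particular $j\ge0.8k$. Put $i=\lfloor j/4\rfloor$, so that $i\ge k/6$.

Let $d$ be the product of any $i$ of the prime factors of $m$. Then $d\ge m/Y^{j-i}\ge Y^i/(2H)$. For a fixed value of $n-m$, the integer $n$ lies in a fixed reduced class modulo $d$. Detecting this class by characters gives
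$$E_j\le\frac{8H\,j!}{T}\sum_d\frac1{\varphi(d)}\sum_{\chi\bmod d}|S(\chi)|^j,\qquad S(\chi)=\sum_{p\le Y}\chi(p). \tag{4}$$
Here $d$ runs over products of $i$ primes $\le Y$ with $d\ge Y^i/(2H)$.

If the primitive character $\chi^*$ induces $\chi$, then $|S(\chi)|^j\le2^j(|S(\chi^*)|^j+i^j)$. The terms $i^j$ contribute at most
$$2^jY^ii^j\le2^jY^jL^{-j/2}$$
to the double sum in (4).

For the other terms, suppose that the conductor of $\chi$ has $u\le i$ prime factors. Each such conductor divides at most $Y^{i-u}/(i-u)!$ of the moduli $d$. Apply the large sieve to $S(\chi)^{2u}$, and use $|S(\chi)|\le Y$ for the remaining $j-4u$ factors. This gives
$$\sum_{f\le Y^u}\ \sum_{\substack{\chi\bmod f\\ \text{primitive}}}|S(\chi)|^j\le2\,(2u)!\,Y^j .$$
Since $\varphi(d)\ge2^{-i}d$, these terms contribute at most
$$C^kHY^j\sum_{u=0}^i\frac{(2u)!}{(i-u)!\,Y^u}$$
to the double sum. As $L^{1/2}\le i\le L$,
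$$\frac{(2u)!}{(i-u)!\,Y^u}\le C^ii^{-i}\Big(\frac{i^3}Y\Big)^u\le C^i\max\Big(\frac1i,\frac{i^2}Y\Big)^i\le C^kL^{-\kappa k/6}.$$
Finally $Y^j/T\le H$. Therefore $E_j\le C^kj!\,H^3L^{-\kappa k/6}\le j!\,L^{-\epsilon k}$, as required. ∎

The saving in Lemma 6 disappears as $Y$ approaches $L^2$. There the mean value theorem bounds the probability of a nearly maximal value by about $T^{-1/2}$. The next lemma saves a further power of $T$. It is suggested by the equidistribution of multiplicative subgroups of finite fields [5].

**Lemma 7.** There is an absolute constant $\kappa\in(0,1/10)$ such that, for $1\le Y\le L^{2+\kappa}$ and $|b_p|\le1$,
$$\mathbb P\Big(\Big|\sum_{Y<p\le2Y}\frac{b_p}{p^{1/2+it}}\Big|\ge L^{1-\kappa}\Big)\le T^{-1/2-\kappa}.$$

*Proof.* Take $r$ and $\epsilon_0$ from Theorem B. Put $\eta=\epsilon_0/4$ and $\kappa=\eta/(10r+10)$. By the trivial bound we may assume $Y\ge L^{2-3\kappa}$. Let $N=Y^{1+o(1)}$ be the number of primes in $(Y,2Y]$.

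Put $k_1=\lceil2L/\log Y\rceil$ and $k=rk_1$. Let $m$ and $m'$ be independent random integers, each a product of $k$ independent uniformly chosen primes in $(Y,2Y]$. Write $\Pr$ and $\mathbf E$ for probability and expectation over these choices, and put
$$\Pi=\Pr\big(|\log(m/m')|\le1/T\big).$$
By Markov's inequality and (2), the probability in the lemma is
$$\ll\big(Y/L^{2-2\kappa}\big)^k\,\Pi\le L^{3\kappa k}\,\Pi\le T^{4r\kappa}\,\Pi. \tag{5}$$

*Step 1: reduction to distribution modulo one.* Let $k_0$ be the largest integer with $(2Y)^{k_0}\le T^{1-\eta}$. Write $m'=m_0m_1$, where $m_0$ is the product of the first $k_0$ chosen primes. The variable $m_0$ takes any given value with probability at most
$$k_0!/N^{k_0}\le(L/N)^{k_0}\le T^{-(1-\eta)/2+\kappa}.$$
The event defining $\Pi$ forces $|m/m_1-m_0|\le2T^{-\eta}$, and this determines the integer $m_0$ from $m$ and $m_1$. Hence
$$\Pi\le T^{-(1-\eta)/2+\kappa}\Pr\big(\|m/m_1\|\le2T^{-\eta}\big), \tag{6}$$
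where $\|\cdot\|$ is the distance to the nearest integer.

*Step 2: non-concentration.* Write $m=u_1\cdots u_r$, where each $u_i$ is a product of $k_1$ of the chosen primes. Split into cases according to the dyadic intervals $u_i\in(2^{e_i-1},2^{e_i}]$. There are $T^{o(1)}$ cases. In each case, let $\nu_i$ be the law of $u_i/2^{e_i}$ restricted to $(1/2,1]$, without normalization.

Let $T^{-2}\le\varrho\le T^{-\epsilon_0/2}$. Let $l$ be the largest integer with $(2Y)^l\le1/(8\varrho)$, and note that $l\le k_1$. Condition on all but $l$ of the primes in $u_i$. The requirement
$$u_i/2^{e_i}\in[x-\varrho,x+\varrho]\cap(1/2,1]$$
confines the product of the remaining $l$ primes to an interval whose endpoints have ratio at most $1+4\varrho$. That product is an integer at most $1/(8\varrho)$, so it has at most one admissible value. Therefore
$$\nu_i([x-\varrho,x+\varrho])\le l!/N^l\le(L/N)^l\le Y^{-l/3}\le\varrho^{1/4}.$$

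*Step 3: Fourier decay.* Fix $m_1$, and let $1\le j\le J=\lfloor T^\eta/4\rfloor$. We always have $m/m_1=Y^{k_0}2^{O(k)}=T^{1-\eta+o(1)}$. So in every nonempty case the frequency $\xi=j2^{e_1+\dots+e_r}/m_1$ lies in $[T^{1/2},T^2]$.

Step 2 verifies the hypothesis of Theorem B. Summing over the cases and averaging over $m_1$, we get
$$|\mathbf E\,e(jm/m_1)|\le T^{-\epsilon_0/2+o(1)}\le T^{-\eta}.$$
The Fejér kernel now gives
$$\Pr\big(\|m/m_1\|\le2T^{-\eta}\big)\ll\frac1J\sum_{|j|<J}|\mathbf E\,e(jm/m_1)|\ll T^{-\eta}.$$
By (5) and (6), the probability in the lemma is $\ll T^{-1/2-\eta/2+(4r+1)\kappa}$. Since $(4r+2)\kappa<\eta/2$, the lemma follows. ∎

## 5. Proof of Theorem 4

Let $\kappa$ be the constant in Lemma 7, and put $c=\kappa/80$. Let $V_0$ be a large integer depending on $q$. Write $s=\frac12+\alpha+it$. For integers $V_0\le V\le V^*$ put
$$X_V=T^{1/V},\qquad\lambda_V=\log\Big(1+\frac V{\alpha L}\Big),\qquad\tau_V=1+\frac{\lambda_V}{\log V}.$$
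In this range $X_V\ge L^2/2$ and $V\log V\le L/2$. Also $X_{V^*}\le L^2$.

### Separating the small primes

We treat the small primes by the method of Harper [13] and Radziwiłł and Soundararajan [17]. For $j\ge V_0$ put
$$z_j=T^{1/j^4},\qquad U_j(t)=\sum_{z_{j+1}<p\le z_j}\big(p^{-s}+\tfrac12p^{-2s}\big).$$
Note that $U_j=0$ once $z_j<2$. Let $w$ be the weight of Lemma 5 with $X=X_V$, and put
$$c_p=w(p)-p^{-\alpha}\mathbf 1_{p\le z_V},\qquad Q_V(t)=\sum_{p\le X_V}\frac{c_p}{p^{1/2+it}}.$$

By Mertens' theorem, $\sum_{z_V<p\le X_V}1/p\ll\log V$. Using (3) for the prime squares and higher powers, we deduce from Lemma 5 that
$$\log\frac1{|\zeta(s)|}\le V\lambda_V-\Re\sum_{j\ge V}U_j+|Q_V|+O(\lambda_V+\log V). \tag{7}$$

Let $K=\lceil2q\rceil+1$ and
$$N_V(t)=\prod_{j>V}\ \sum_{l=0}^{Kj}\frac{(-qU_j(t)/2)^l}{l!}.$$
This Dirichlet polynomial has length at most $T^{K/V^2}\le X_V$. If $|U_j|\le j$, then the $j$-th factor approximates $e^{-qU_j/2}$ with relative error at most $e^{-j}$. Thus
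$$\exp\Big(-q\,\Re\sum_{j>V}U_j\Big)\ll|N_V|^2\qquad\text{if }|U_j|\le j\text{ for all }j>V. \tag{8}$$

**Lemma 8.** Let $P(t)=\sum_{p\le Y}b_pp^{-1/2-it}$, and let $k\ge0$ be an integer with $Y^k\le T/X_V$. Put $\sigma^2=\sum_{p\le Y}|b_p|^2/p$ and $\sigma_1=\sum_{p\le \min(Y,z_V)}|b_p|/p$. Then
$$\mathbb E|N_V|^2|P|^{2k}\ll\mathcal M\,\big(C(k\sigma^2+\sigma_1^2)\big)^k.$$

*Proof.* The polynomial $N_VP^k$ has length at most $T$. By the mean value theorem, it suffices to bound the sum of the squared moduli of its coefficients.

Let the variables $x_p$ be independent and uniform on the unit circle, and let $\mathbf E$ denote expectation over them. Identify $p^{-it}$ with $x_p$. The coefficients of $N_VP^k$ are then dominated in modulus by those of $\Phi R^k$, where
$$\Phi=\prod_{p\le z_V}(1-x_pp^{-1/2-\alpha})^{-q/2},\qquad R=\sum_{p\le Y}|b_p|p^{-1/2}x_p.$$
So it suffices to bound $\mathbf E|\Phi|^2|R|^{2k}$. We have
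$$\mathbf E|\Phi|^2=\prod_{p\le z_V}\Big(1+\frac{q^2}{4p^{1+2\alpha}}+O(p^{-2})\Big)\ll\mathcal M.$$
Under the probability measure with density $|\Phi|^2/\mathbf E|\Phi|^2$, the $x_p$ remain independent and bounded. Their means are $O(p^{-1/2})$ for $p\le z_V$, and zero otherwise. By Hoeffding's inequality, $R$ has $L^{2k}$-norm $O(\sigma_1+\sqrt k\,\sigma)$ under this measure. ∎

### The exceptional sets

For $V=V^*$ we have $U_V=0$. Also (3) gives
$$|Q_{V^*}|\ll(1+\lambda_{V^*})\frac{\sqrt{X_{V^*}}}{\log^2X_{V^*}}\ll\tau_{V^*}V^*.$$
Fix an absolute constant $A\ge3$ that exceeds the implied constant. For $V_0<V\le V^*$ let
$$B_V=\{t\in[T,2T]:\ |Q_V(t)|>A\tau_VV\ \text{ or }\ |U_V(t)|>V\},$$
and put $B_{V_0}=[T,2T]$. Then $B_{V^*}$ is empty.

**Proposition 9.** For $V_0\le V\le V^*$,
$$\mathbb E\big[|N_V|^2\mathbf 1_{B_V}\big]\ll\mathcal M\Big(\frac C{V\log V}\Big)^V\exp\Big(-\frac{c(V\log V)^2}L\Big).$$

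*Proof.* For $V=V_0$ this follows from Lemma 8 with $k=0$.

Let $V>V_0$. Drop the subscripts on $X,\lambda,\tau$, and put
$$h=\log V,\qquad y=\frac{V\log V}L=\frac{\log V}{\log X}\le\frac12.$$
The required bound is $\mathcal M(C/(Vh))^VV^{-cyV}$. We call $\mathbb E[|N_V|^2\mathbf 1_B]$ the *weight* of a set $B$.

Let $Q^{\rm low}$ be the part of $Q_V$ with $p\le\sqrt X$. For integers $0\le i<h/2$, put $Y_i=X^{1-i/h}$, and let $Q^{(i)}$ be the part with
$$\max\big(X^{1-(i+1)/h},\sqrt X\big)<p\le Y_i.$$
Since $1+\pi^2/6<3$, at each point of $B_V$ one of the following holds:
$$|U_V|>V,\qquad|Q^{\rm low}|>\tau V,\qquad|Q^{(i)}|>\frac{\tau V}{(i+1)^2}\ \text{ for some }i.$$
For each $i$, denote the last event by $F_i$.

*Step 1: the first two events.* The prime squares contribute $O(1)$ to $U_V$. So if $|U_V|>V$, then the prime part of $U_V$ exceeds $V/2$ in modulus.

This prime part and $Q^{\rm low}/\tau$ are both supported on $p\le\sqrt X$. By (3) and Mertens' theorem, both satisfy $\sigma+\sigma_1\ll h$ in the notation of Lemma 8. That lemma with $k=2V-2$ shows that the first two events have weight
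$$\ll\mathcal M(Ch^2/V)^{2V-2}\ll\mathcal MC^VV^{-3V/2}.$$
This is acceptable.

*Step 2: the basic bound for $F_i$.* The second estimate in (3) shows that the coefficients $c_p$ of $Q^{(i)}$ are $O(\tau(i+1))$. Since $\log X\ge h$, the primes in $Q^{(i)}$ satisfy $\sum1/p\ll1/h$. Thus $\sigma^2\ll\tau^2(i+1)^2/h$, and $\sigma_1=0$.

Take $k=\lfloor(V-1)(1+i/h)\rfloor$. Then $Y_i^k\le T/X$ and $V+Vi/h-3\le k\le2V$. By Lemma 8 and the identity $V^{1/h}=e$, the weight of $F_i$ is
$$\ll\mathcal M\Big(\frac{C(i+1)^6}{Vh}\Big)^k\ll\mathcal M\Big(\frac{C(i+1)^{12}e^{-i}}{Vh}\Big)^V\ll\mathcal M\Big(\frac C{Vh}\Big)^Ve^{-iV/2}. \tag{9}$$

If $V\le L/\log^2L$, then $V^{cy}\ll1$, and summing (9) over $i$ finishes the proof. From now on let $V>L/\log^2L$. Then $z_V<2$, so $N_V=1$ and $U_V=0$.

*Step 3: the case $X\ge L^{2+\kappa}$.* If $i/h\ge\kappa y/4$, then $e^{-iV/2}\le V^{-cyV}$, and (9) suffices.

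Otherwise $Y_i\ge XV^{-\kappa/4}\ge L^{2+\kappa/2}$. Take $k=\lfloor V(1+i/h+cy)\rfloor$. Then $V\le k\le2V$ and
$$Y_i^k\le T^{1+cy}=TV^{cV}\le TL^{ck}.$$
Apply Lemma 6, with $\kappa/2$ in place of $\kappa$, to $Q^{(i)}/(C\tau(i+1))$. Since $L^{-c}\ll1/h$, we obtain
$$\mathbb P(F_i)\ll\Big(\frac{C(i+1)^6}{Vh}\Big)^k\ll\Big(\frac{C(i+1)^{12}e^{-i}}{Vh}\Big)^VV^{-cyV}.$$
The sum over the $O(h)$ values of $i$ is acceptable.

*Step 4: the case $X<L^{2+\kappa}$.* Now $V\asymp L/\log L$, and all the coefficients $c_p$ are $O(\tau\log L)$. Split $Q_V$ into $O(\log L)$ dyadic pieces, and divide each by $C\tau\log L$ so that its coefficients are bounded by 1. On $B_V$, one of the resulting sums has modulus $\gg L/\log^3L$. Lemma 7 gives
$$\mathbb P(B_V)\ll T^{-1/2-\kappa}\log L.$$
This suffices, because $(Vh)^VV^{cyV}\le T^{1/2+c/4+o(1)}$. ∎

### Completion of the proof

For each $t$, let $V$ be the largest index with $t\in B_V$. Then $V_0\le V<V^*$. Moreover $|U_j|\le j$ for all $j>V$, and $|Q_{V+1}|\le A\tau_{V+1}(V+1)$.

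Apply (7) with $V+1$ in place of $V$. Using $\lambda_{V+1}\le\lambda_V+1$ and (8), we get
$$|\zeta(s)|^{-q}\le e^{qV\lambda_V+O(\tau_VV)}|N_V|^2\le\Big(C\Big(1+\frac V{\alpha L}\Big)^{q+C/\log V}\Big)^V|N_V|^2.$$
Integrate over the points $t$ with a given value of $V$, all of which lie in $B_V$. Apply Proposition 9 and sum over $V$. This proves (1). ∎

## 6. Proofs of Theorems 1–3

### Proof of Theorem 3

The lower bounds are Gonek's [11]. In both parts $\alpha L\ge1$, so $(1+V/(\alpha L))^{C/\log V}\ll1$.

For $q=1$, the sum in (1) is therefore at most $\sum_{V\ge3}(C/\log V)^V\ll1$. This proves (i).

For $q>1$, the quantity raised to the power $V$ in (1) is
$$\ll\frac1{V\log V}+\frac{V^{q-1}}{(\alpha L)^q\log V}\,e^{-cV\log^2V/L}.$$
The second term is $o(1)$ for $V\le\sqrt L$. For $V>\sqrt L$ it is
$$\ll\alpha^{-q}L^{-1}(\log L)^{1-2q}\le C_1^{-q}.$$
So the sum in (1) is bounded once $C_1$ is large. This proves (ii). ∎

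### Proof of Theorem 1

We first show that, for small $\alpha>0$,
$$\sup_{T\ge T_0}I_1(\alpha,T)\le e^{CW},\qquad\text{where}\quad W=\frac1{\alpha\log^3(1/\alpha)}. \tag{10}$$

In (1) we have $1+V/(\alpha L)\le2/\alpha$. So the terms with $V\le\alpha^{-1/2}$ contribute at most $\exp(O(\alpha^{-1/2}\log(1/\alpha)))\le e^W$.

For $V>\alpha^{-1/2}$ we have $(2/\alpha)^{C/\log V}\ll1$. The inequality $e^{-u}\le\min(1,1/u)$ gives
$$\frac1{V\log V}\Big(1+\frac V{\alpha L}\Big)e^{-cV\log^2V/L}\le\frac1{V\log V}+\frac1{c\,\alpha V\log^3V}\ll\frac WV.$$
These terms therefore contribute at most $\sum_V(CW/V)^V\le e^{CW}$. Since $\mathcal M\le\alpha^{-1/4}$, this proves (10).

We may assume that $x$ is an integer. Mellin inversion gives
$$M(x)=\frac1{2\pi i}\int_{(1/2+\alpha)}\frac{(x+1)^{s+1}-x^{s+1}}{s(s+1)\zeta(s)}\,ds.$$
The move to this line is justified by Littlewood's bound $1/\zeta(s)\ll_{\alpha,\varepsilon}(1+|t|)^\varepsilon$, valid under RH for $\Re s\ge\frac12+\alpha$ [16, Chapter 13].

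The integrand is
$$\ll x^{1/2+\alpha}\min(|s|^{-1},x|s|^{-2})\,|\zeta(s)|^{-1}.$$
For $|t|\le T_0$ we have $1/\zeta(s)\ll\alpha^{-O(1)}$, since only finitely many zeros lie nearby. Applying (10) on each dyadic range above $T_0$, we get
$$M(x)\ll\sqrt x\,(\log x)\exp\Big(\alpha\log x+\frac C{\alpha\log^3(1/\alpha)}\Big).$$
The choice $\alpha=(\log x)^{-1/2}(\log\log x)^{-3/2}$ proves the theorem. ∎

### Proof of Theorem 2

Put $q=p/(p-1)\in(1,2]$. Under RH,
$$\frac1{s\zeta(s)}=\int_0^\infty M(e^v)e^{-sv}\,dv\qquad(\Re s>1/2).$$
The Hausdorff–Young inequality on the line $s=\frac12+\alpha+it$ gives
$$\Big(\int_1^x\Big|\frac{M(u)}{\sqrt u}\Big|^p\frac{du}u\Big)^{1/p}\ll x^\alpha J(\alpha)^{1/q},\qquad\text{where}\quad J(\alpha)=\int_{\mathbb R}\frac{dt}{|s\zeta(s)|^q}. \tag{11}$$

Let $\delta=\min((q-1)/2,\,c/24)$. Treating $y\le1/8$ and $y>1/8$ separately, one checks that
$$\frac{q-1-\delta}y+cy\ge2(q-1)+\delta\qquad(0<y\le1/2).$$
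Taking $y=V\log V/L$, we deduce that for $3\le V\le V^*$,
$$T^{1-q}\exp\big(-c(V\log V)^2/L\big)\le T^{-\delta}\,V^{-(2q-2+\delta)V}.$$
Multiply (1) by $T^{1-q}$ and sum over dyadic $T\ge T_0$. Including the range $|t|\le T_0$, we find that for small $\alpha$,
$$J(\alpha)\ll\alpha^{-O(1)}\sum_{V\ge3}\Big(\frac{C(2/\alpha)^{q+C/\log V}}{V^{2q-1+\delta}}\Big)^V.$$

Put $\nu=q/(2q-1+\delta)$ and $W=\alpha^{-\nu}$. The terms with $V\le\sqrt W$ contribute $\exp(O(\sqrt W\log W))$. Each of the others is at most $(CW/V)^{(2q-1+\delta)V}$. Hence $J(\alpha)\le e^{O(W)}$.

With $\alpha=(\log x)^{-1/(1+\nu)}$, the right side of (11) is $\exp\big(O((\log x)^{\nu/(1+\nu)})\big)$. Finally,
$$\frac\nu{1+\nu}=\frac q{3q-1+\delta}<\frac q{3q-1}=\frac p{2p+1}.$$
Any $\theta_p$ strictly between $\nu/(1+\nu)$ and $p/(2p+1)$ is admissible. The last assertion of the theorem follows from Chebyshev's inequality. ∎

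**Remark.** Assume RH, and suppose that the bound in Theorem 2 holds for $p=2$ with an exponent $\theta\in(0,1)$. By Cauchy–Schwarz,
$$|s\zeta(s)|^{-1}\le\exp\big(O(\alpha^{-\theta/(1-\theta)})\big)\qquad(\Re s=\tfrac12+\alpha).$$
Let $\rho=\frac12+i\gamma$ be a zero of multiplicity $m$, with $\gamma$ large. Choose $\alpha$ so that $\alpha^{-\theta/(1-\theta)}=\log\gamma/\log\log\gamma$. Then $|\zeta(\rho+\alpha)|\ge\gamma^{-1-o(1)}$.

On the disc of radius $1/\log\log\gamma$ about $\rho$ we have $|\zeta|\le\gamma^{o(1)}$. Schwarz's lemma therefore gives $|\zeta(\rho+\alpha)|\le(\alpha\log\log\gamma)^m\gamma^{o(1)}$. Hence
$$m\le\Big(\frac\theta{1-\theta}+o(1)\Big)\frac{\log\gamma}{\log\log\gamma}.$$
Thus any $\theta<1/3$ would improve the constant 1/2 of Goldston and Gonek [10].
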